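\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\zz}{\mathbb Z}
\newcommand{\cc}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\ee}{\mathbb E}
\newcommand{\I}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\uno}[1]{\mathbf 1_{#1}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Solution of the Kolmogorov equation for ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

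\begin{abstract}
We give a formula for the transition probabilities of the ASEP height function with general initial data. It is a convergent series of contour integrals in which the initial and final profiles enter symmetrically, and it is proved by checking the Kolmogorov backward equation. For initial data made of finitely many narrow wedges we deduce that, once an explicit noise of order one is added to the heights, the multi-point distributions of ASEP are within $O(t^{-2/3})$ of those of TASEP.
\end{abstract}

\maketitle

\section{Introduction}

Fix $q\in(0,1)$. In the \emph{asymmetric simple exclusion process} (ASEP) each site of $\zz$ holds at most one particle. A particle moves to an empty neighbouring site at rate $1$ if that site is on its right, and at rate $q$ if it is on its left. We encode the occupation variables $\eta_x\in\{0,1\}$ by a \emph{height function} $h:\zz\to\zz$, with $h(0)$ even and $h(x+1)-h(x)=2\eta_x-1$. We write $\eta_x=\eta_x(h)$ and
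\[n_x(h)=\tfrac12(x+h(x)),\qquad\text{so that}\qquad n_{x+1}=n_x+\eta_x.\]
The height function $h_t$ is a Markov process with generator
\[\cL f(h)=\sum_{x\text{ local max}}\big[f(h-2\cdot\uno{x})-f(h)\big]+q\sum_{x\text{ local min}}\big[f(h+2\cdot\uno{x})-f(h)\big].\]
We take initial data in the countable set $\cW$ of height functions with $\eta_x=1$ for $x\ll0$ and $\eta_x=0$ for $x\gg0$. Every height function is a local limit of elements of $\cW$, so these initial data determine the process.

For $q=0$, which is TASEP, Matetski, Quastel and Remenik \cite{MQR21} expressed $\pp_h(h_t\le g)$ as a Fredholm determinant whose kernel is assembled from one piece depending on $h$, one on $g$ and one on $t$. Its scaling limit defines the KPZ fixed point. Nica, Quastel and Remenik \cite{NQR20} then checked this determinant directly against the backward equation, using the fact that moving one particle changes the kernel by a rank one operator. Their argument allows jumps to the left if they push other particles, but it does not apply to ASEP.

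There are formulas for ASEP with general initial data. Tracy and Widom \cite{TW08} wrote the transition probabilities of $N$ particles as $N$-fold integrals, and duality \cite{Sch97,BCS14,BCPS15} gives $k$-fold integrals for the $k$-th $q$-moments. These expressions have no scaling limit as they stand, and they have been resummed into ones that do for only a short list of initial conditions. Our purpose is to give the counterpart of the TASEP formula for every $q$, every $h$ and any number of observation points.

We need three ingredients. The first is a substitute for the indicator of $h\le g$. Let $g$ be a height function such that $\check g(x):=-g(-x)$ belongs to $\cW$. For $h\in\cW$ put
\begin{equation}\label{eq:D}
d_x=\tfrac12\big(g(x)-h(x)\big),\qquad D(h,g)=\prod_{x:\ d_x>d_{x-1}}\big(1-q^{d_x}\big).
\end{equation}
The increments of $d$ are $0$ or $\pm1$, and $d_x\to+\infty$ at both ends. Hence $D(h,g)\in(0,1]$ if $h\le g$, and $D(h,g)=0$ otherwise. As $q\to0$ we have $D(h,g)\to\uno{h\le g}$. Write $(a)_\infty=\prod_{j\ge0}(1-aq^j)$ and $(q)_k=\prod_{j=1}^k(1-q^j)$. If $g$ has a single local minimum, at $y$, then $D(h,g)=(q^{d_y+1})_\infty$.

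The second ingredient is a transform of height functions. We consider sequences $G=(G_m)_{m\ge0}$, where $G_m(U;V)$ is a symmetric function of $U=(u_1,\dots,u_m)$ and of $V=(v_1,\dots,v_m)$, such that
\begin{equation}\label{eq:stable}
G_{m+1}(U,w;V,w)=G_m(U;V).
\end{equation}
Such a sequence is a function of the \emph{divisor} $\delta=U-V:=\sum_i[u_i]-\sum_i[v_i]$. We write $G(\delta)$ or $G(U;V)$; in particular $G(0)=G_0$. Two examples are
\[F_{x,n}(\delta)=\prod_{i=1}^m\Big(\frac{1+u_i}{1+v_i}\Big)^{x}\Big(\frac{v_i}{u_i}\Big)^{n}\quad(x,n\in\zz),\qquad
\cE(\delta)=(1-q)\sum_{i=1}^m\Big(\frac1{1+v_i}-\frac1{1+u_i}\Big).\]
For a rational function $e$ of one variable define the difference operator
\begin{equation}\label{eq:X}
X[e]G(U;V)=\sum_{i=1}^m\gamma_i\,e(v_i)\,G(U;v_1,\dots,qv_i,\dots,v_m),\qquad
\gamma_i=\frac{\prod_{j}(1-v_i/u_j)}{\prod_{j\ne i}(1-v_i/v_j)}.
\end{equation}
With $\xi(z)=\frac{1+qz}{1+z}$, let
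\[X_x=X[\xi^x],\qquad A_x=X\Big[\frac{\xi(z)^x}{1+z}\Big]=\frac{X_{x+1}-qX_x}{1-q}.\]
The transform of $h\in\cW$ is obtained by applying one such operator for each particle:
\begin{equation}\label{eq:H}
H_h=M_{L-1}\cdots M_{-L+1}M_{-L}\,F_{-L,\,n_{-L}(h)},\qquad M_x=M_x(h)=1-\eta_x(h)\,q^{-n_x(h)}A_x.
\end{equation}
Here $L$ is any integer such that all local extrema of $h$ lie in $(-L,L)$. We will see that $H_h$ does not depend on $L$. If $h$ is a wedge with its peak at $x$, then $H_h=F_{x,n_x(h)}$.

The third ingredient is the linear functional
\begin{equation}\label{eq:I}
\cI[G]=\sum_{m\ge0}\frac1{m!^2}\oint\prod_{i=1}^m\frac{\dd u_i}{2\pi\I u_i}\frac{\dd v_i}{2\pi\I v_i}\ \Pi(U;V)\,G(U;V),
\end{equation}
where
\[\Pi(U;V)=(q)_\infty^{2m}\,\frac{\prod_{i\ne j}(u_i/u_j)_\infty(v_i/v_j)_\infty}{\prod_{i,j}(u_i/v_j)_\infty(v_j/u_i)_\infty}.\]
The contours are the positively oriented circles $|u_i|=r$ and $|v_i|=1/r$, with $\sqrt q<r<1$.

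\begin{thm}\label{thm:main}
Let $h,\check g\in\cW$ and $t\ge0$. Then
\begin{equation}\label{eq:main}
\ee_h\big[D(h_t,g)\big]=\cI\big[e^{t\cE}\,H_h\,H_{\check g}\big].
\end{equation}
More generally, if $y_1\le\dots\le y_k$ lie weakly to the left of every local minimum of $g$, then
\begin{equation}\label{eq:main2}
\ee_h\Big[D(h_t,g)\prod_{i=1}^kq^{-n_{y_i}(h_t)}\Big]=\cI\big[e^{t\cE}\,H_h\cdot X_{-y_1}\cdots X_{-y_k}H_{\check g}\big].
\end{equation}
The $m$-th term of either series does not depend on $r$ and is $O(e^{-cm^2})$ for some $c>0$.
\end{thm}

\begin{rem}
The theorem gives the law of $h_t$ on any interval $[y_0,y]$ explicitly. Let $f$ be a height function. Once $h_t(x+1)=f(x+1)$ is known, $q^{-n_x(h_t)}$ has two possible values. Let $\ell_x$ be the affine function equal to $1$ at $q^{-n_x(f)}$ and to $0$ at the other value. Put $g_j(x)=f(y)-2j+|x-y|$. Multiplying Euler's series for $(z)_\infty$ and $1/(z)_\infty$ gives
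\[\uno{h_t=f\text{ on }[y_0,y]}=\frac1{(q)_\infty}\sum_{j\ge0}\frac{(-1)^jq^{j(j-1)/2}}{(q)_j}\,D(h_t,g_j)\prod_{x=y_0}^{y-1}\ell_x\big(q^{-n_x(h_t)}\big),\]
and \eqref{eq:main2} evaluates the expectation of each term.
\end{rem}

Unlike the $N$-particle and moment formulas, \eqref{eq:main} can be analysed term by term under the KPZ scaling. In Section \ref{sec:comp} we write $H_h$ as an integral with one group of variables for each corner of $h$. The dependence on $q$ is then almost entirely in one explicit factor, which is close to $1$ near the critical point. This leads to a sharp comparison with TASEP.

Call a nonempty set of points $(x_i,b_i)$ \emph{$(K,\tau)$-regular} if it has at most $K$ elements, $|x_i|\le K\tau^{2/3}$, $|b_i|\le K\tau^{1/3}$, and $|x_i-x_j|\ge\tau^{2/3}/K$ for $i\ne j$. Let $\chi_1,\chi_2,\dots$ be i.i.d.\ nonnegative integer random variables, independent of the process, with $\pp(\chi_j\le d)=(q^{d+1})_\infty$.

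\begin{thm}\label{thm:comp}
For every $q\in(0,1)$ and $K\ge1$ there is a $C<\infty$ with the following property. Let $\tau\ge1$, $h\in\cW$, $y_j\in\zz$ and $a_j\in\mathbb R$. Suppose that the points $(x,h(x))$, with $x$ a local maximum of $h$, form a $(K,\tau)$-regular set, and that so do the points $(y_j,a_j+\tau/2)$. Then
\[\Big|\,\pp_h^{\rm ASEP}\big(h_{\tau/(1-q)}(y_j)+2\chi_j\le a_j\ \forall j\big)-\pp_h^{\rm TASEP}\big(h_\tau(y_j)\le a_j\ \forall j\big)\Big|\le C\tau^{-2/3}.\]
\end{thm}

Together with \cite{MQR21}, this shows that ASEP started from finitely many narrow wedges converges to the KPZ fixed point. The convergence itself is known by other methods, and for more general data \cite{QS23,ACH24a,ACH24b}. The new content of Theorem \ref{thm:comp} is the size of the error, which is far below the lattice spacing $\tau^{-1/3}$ of the rescaled heights. We carry out asymptotics only for a bounded number of wedges, and we do not claim that \eqref{eq:main} is a Fredholm determinant when $q>0$.

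\smallskip

Formulas for ASEP that are suitable for asymptotics begin with the one-point distribution for step initial data \cite{TW09a}; see also \cite{BCS14,BO17}. They were extended to step Bernoulli \cite{TW09b}, stationary \cite{Agg18} and half-flat \cite{OQR16,DM24} data, and there is a Pfaffian formula in the flat case \cite{OQR17}. The closest multi-point result we know is Dimitrov's \cite{Dim23}. It treats two points in the stochastic six-vertex model with step data, with asymptotics for small values of the parameters. Cross terms made of $q$-Pochhammer symbols, like ours, are the main difficulty there. The variable $\chi_j$ appears in the one-point identities of Imamura, Mucciconi and Sasamoto \cite{IMS22}, and its mean appears in the finite time correction found by Ferrari and Frings \cite{FF11} for step data. For totally asymmetric models the method of \cite{NQR20} has been used for polynuclear growth \cite{MQR22} and for half-space TASEP \cite{Zha24}, and general initial data have recently been treated on a ring \cite{BLL26} and on an interval \cite{LYZ26}.

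Several of our tools come from elsewhere. The function $D$ has the form of the Hall--Littlewood Gibbs weight of \cite{CD18} and of the orthogonal duality functions of \cite{CFG21}. The bond by bond computation in Section \ref{sec:kolm} is an operator version of Sch\"utz's duality \cite{Sch97}. The operator $X_0$ is conjugate to Macdonald's difference operator in the $q$-Whittaker case \cite{Mac95,BC14}, and the function of it used in Section \ref{sec:comp} is an operator of Noumi type \cite{NS21}. The operators $X_x$ and their adjoints are modelled on the quantum group generators of \cite{BF05}.

\section{Kolmogorov equation for ASEP}\label{sec:kolm}

In this section we show that the right hand side of \eqref{eq:main2} is well defined and satisfies the backward equation. This reduces Theorem \ref{thm:main} to the case $t=0$.

We start with some identities. Let
\[\kappa_\delta(z)=\prod_{j=1}^m\frac{1-z/u_j}{1-z/v_j},\qquad\sigma_z=[qz]-[z].\]
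Replacing $v_i$ by $qv_i$ changes $\delta$ to $\delta-\sigma_{v_i}$, and the residue of $\kappa_\delta(z)/z$ at $v_i$ is $-\gamma_i$. We have $\kappa_\delta(\infty)=F_{0,1}$, $\kappa_\delta(-1)=F_{1,1}$ and $(1-q)\kappa_\delta'(-1)=\cE F_{1,1}$. Summing the residues of $\frac{\kappa_\delta(z)}{z}$, $\frac{\kappa_\delta(z)}{z(1+z)}$ and $\frac{\kappa_\delta(z)}{(1+z)^2}$ therefore gives
\begin{equation}\label{eq:three}
X_01=1-F_{0,1},\qquad(1-A_0)1=F_{1,1},\qquad(A_0-A_1)1=\cE F_{1,1}.
\end{equation}
Since $F_{x,n}(\sigma_z)=q^{-n}\xi(z)^x$, we also have
\begin{equation}\label{eq:conj}
q^{-n}X[\xi^xe]\,(F_{x,n}G)=F_{x,n}\,X[e]G.
\end{equation}
Thus $(1-q^{-n}A_x)F_{x,n}=F_{x+1,n+1}$, which shows that \eqref{eq:H} does not depend on $L$.

\subsection{Convergence of the series}

Let $\Omega=\cc\setminus\{0,-1\}$. Let $\cA$ be the algebra of functions of divisors $G$ such that each $G_m$ is rational and holomorphic on $\Omega^{2m}$, and such that for every compact $\Omega'\subset\Omega$ there is a $C$ with $|G_m|\le C^{m+1}$ on $(\Omega')^{2m}$ for all $m$. Let $\cA_x$ consist of the $G\in\cA$ for which $\prod_i(1+v_i)^x\,G_m$ has no pole at $v_i=-1$. Then $F_{x,n}\in\cA_x\subset\cA_{x+1}$.

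\begin{lem}\label{lem:class}
$X_x$ maps $\cA_x$ into itself.
\end{lem}

\begin{proof}
Let $G\in\cA_x$. The function $z\mapsto\xi(z)^xG(\delta-\sigma_z)$ has no pole at $-1/q$, so its only finite poles are $0$ and $-1$. By \eqref{eq:stable},
\[X_xG(\delta)=-\oint\frac{\dd z}{2\pi\I z}\,\kappa_\delta(z)\,\xi(z)^x\,G(\delta-\sigma_z),\]
where the contour is a large circle minus two small circles around $0$ and $-1$. The same contour serves for all $m$ and all variables in a given compact subset of $\Omega$. Hence $X_xG\in\cA$. By \eqref{eq:X}, its pole at $v_i=-1$ has order at most $x$.
\end{proof}

It follows that $H_h\in\cA_x$, where $x$ is the rightmost local maximum of $h$. Under the hypotheses of Theorem \ref{thm:main} it also follows that $X_{-y_1}\cdots X_{-y_k}H_{\check g}\in\cA$.

Next we bound $\Pi$. Write $\sC(U;V)=\det[1/(u_i-v_j)]_{i,j=1}^m$ for the Cauchy determinant. Put $p_k(\delta)=\sum_i(u_i^k-v_i^k)$ and
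\[B(\delta,\delta')=\sum_{k\ge1}\frac{q^k}{k(1-q^k)}\,p_k(\delta)\,p_{-k}(\delta').\]
This series converges when the ratio of the moduli of any two of the variables is less than $1/q$. From $\log(qa)_\infty=-\sum_k\frac{q^ka^k}{k(1-q^k)}$ and Cauchy's product formula,
\begin{equation}\label{eq:Pi}
\Pi(U;V)=(-1)^m\,\sC(U;V)^2\,e^{-B(\delta,\delta)}\prod_iu_iv_i.
\end{equation}

\begin{lem}\label{lem:cauchy}
Let $0<\ep\le1$. Suppose that all $u_i,v_j$ have modulus in $[\frac12,2]$, that $|u_i|=\varrho$ for all $i$, and that $\big|\log|v_j/\varrho|\big|\ge\ep$ for all $j$. Then $|\sC(U;V)|\le(C/\ep)^me^{-\ep m^2/8}$ for an absolute constant $C$.
\end{lem}

\begin{proof}
The geometric series gives $\frac1{u_i-v_j}=\sum_{l\in\zz}(u_i/\varrho)^lb_l(v_j)$ with $|b_l(v_j)|\le2e^{-\ep|l|}$. By the Cauchy--Binet formula and Hadamard's inequality,
\[|\sC(U;V)|\le(2m)^m\sum_{l_1<\dots<l_m}e^{-\ep\sum|l_i|}.\]
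Since $\sum|l_i|\ge(m^2-1)/4$, the last sum is at most $e^{-\ep(m^2-1)/8}\frac1{m!}\big(\sum_le^{-\ep|l|/2}\big)^m$.
\end{proof}

Take $r=e^{-\ep}$ in \eqref{eq:I}. On the contours, $p_k(\delta)=r^ka-r^{-k}b$ and $p_{-k}(\delta)=r^{-k}\bar a-r^k\bar b$ with $|a|,|b|\le m$. Therefore
\[\Re\big(p_k(\delta)p_{-k}(\delta)\big)=|a-b|^2-(r^{-k}-r^k)^2\Re(a\bar b)\ge-(r^{-k}-r^k)^2m^2.\]
So $|e^{-B(\delta,\delta)}|\le e^{C\ep^2m^2}$ for small $\ep$. By Lemma \ref{lem:cauchy}, if we fix $r$ close enough to $1$ then
\begin{equation}\label{eq:Pibound}
|\Pi(U;V)|\le C^me^{-cm^2}.
\end{equation}
On the contours $|\cE|\le Cm$. Hence for $G\in\cA$ the series $\cI[e^{t\cE}G]$ converges as claimed in Theorem \ref{thm:main}, and it is an entire function of $t$ with derivative $\cI[\cE e^{t\cE}G]$. Its terms do not depend on $r\in(\sqrt q,1)$, by Cauchy's theorem.

\subsection{The equation}

The role played for TASEP by rank one perturbations is played here by a quadratic relation.

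\begin{lem}\label{lem:quad}
For every $e$,\ \ $X[\xi e]^2-(1+q)\,X[\xi e]\,X[e]+q\,X[e]^2=0$.
\end{lem}

\begin{proof}
Expand the products as double sums, in which the left factor shifts $v_i$ and the right factor then shifts the $j$-th variable. Let $z=v_i$, and let $z'$ be the $j$-th variable after the first shift. The $(i,j)$ term of the combination carries the factor
\[e(z)e(z')\big[\xi(z)\xi(z')-(1+q)\xi(z)+q\big]=e(z)e(z')\frac{(1-q)(qz-z')}{(1+z)(1+z')}.\]
For $j=i$ we have $z'=qz$, and the factor vanishes. For $j\ne i$ the remaining coefficient is $\gamma_i\gamma_j\frac{q(v_i-v_j)}{qv_i-v_j}$. The product of the two is antisymmetric in $i$ and $j$, so the terms $(i,j)$ and $(j,i)$ cancel.
\end{proof}

\begin{prop}\label{prop:eigen}
$\cL H_h=\cE H_h$, where $\cL$ acts on the variable $h$.
\end{prop}

\begin{proof}
We have $\cE(\sigma_z)=\xi(z)+q/\xi(z)-1-q$. Regarding $\cE$ as a multiplication operator, this gives $[\cE,A_x]=A_{x+1}+qA_{x-1}-(1+q)A_x$. Hence $[\cE,M_x]=R_x+R_x'$ with
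\[R_x=\eta_xq^{-n_x}(A_x-A_{x+1}),\qquad R'_x=\eta_xq^{1-n_x}(A_x-A_{x-1}).\]
Write $F=F_{-L,n_{-L}}$ and commute $\cE$ through the product \eqref{eq:H}. Since $\eta_{L-1}=0$, we obtain
\begin{multline*}
\cE H_h=\sum_{x=-L}^{L-2}M_{L-1}\cdots M_{x+2}\big(M_{x+1}R_x+R'_{x+1}M_x\big)M_{x-1}\cdots M_{-L}F\\
+M_{L-1}\cdots M_{-L+1}\big(\cE M_{-L}-R_{-L}\big)F.
\end{multline*}
Since $\eta_{-L}=1$, \eqref{eq:conj} and \eqref{eq:three} give $(\cE M_{-L}-R_{-L})F=F\cdot\big(\cE F_{1,1}-(A_0-A_1)1\big)=0$.

A jump across the bond $(x,x+1)$ affects only the factor $M_{x+1}M_x$ of \eqref{eq:H}. Put $n=n_x$. This factor equals $1-q^{-n}A_x$ if $(\eta_x,\eta_{x+1})=(1,0)$, and $1-q^{-n}A_{x+1}$ if $(\eta_x,\eta_{x+1})=(0,1)$. On the other hand, according to the value of $(\eta_x,\eta_{x+1})$,
\[M_{x+1}R_x+R'_{x+1}M_x=\begin{cases}
q^{-n}(A_x-A_{x+1}),&(1,0),\\
q\cdot q^{-n}(A_{x+1}-A_x),&(0,1),\\
0,&(0,0),\\
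q^{-2n-1}\big(A_{x+1}^2-(1+q)A_{x+1}A_x+qA_x^2\big),&(1,1).
\end{cases}\]
The last line is zero by Lemma \ref{lem:quad}. So in all four cases we get the rate of the jump times the resulting change in $M_{x+1}M_x$. No jump is possible across any other bond.
\end{proof}

Let $\Phi_t(h)$ denote the right hand side of \eqref{eq:main2}. At each $h$ the generator is a finite sum, so Proposition \ref{prop:eigen} yields the backward equation
\begin{equation}\label{eq:backward}
\tfrac{\dd}{\dd t}\Phi_t=\cL\Phi_t.
\end{equation}
Since $\Phi_t(h)$ is entire in $t$, it follows that $\Phi_t=\sum_j\frac{t^j}{j!}\cL^j\Phi_0$.

The jump rates are unbounded, so uniqueness needs a short argument. The states accessible from $h$ are in bijection with Young diagrams, each jump adding or removing one box. A diagram with $N$ boxes has $O(1+\sqrt N)$ corners. Hence the chain does not explode, and the matrix $|\cL|$ of absolute values of the entries of $\cL$ satisfies $(|\cL|^j1)(h)\le C_h^j\sqrt{j!}$. Let $f$ be bounded on the accessible states. Write $\ee_hf(h_t)$ as a sum over sequences of jumps and expand the exponential holding factors in powers of $t$. The resulting series is dominated by a multiple of $\sum_j\frac{t^j}{j!}(|\cL|^j1)(h)<\infty$, and rearranging it gives
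\begin{equation}\label{eq:taylor}
\ee_hf(h_t)=\sum_{j\ge0}\frac{t^j}{j!}\,\cL^jf(h).
\end{equation}
The observable in \eqref{eq:main2} is bounded on the accessible states, because $n_y$ is at most the conserved quantity $\lim_{x\to\infty}n_x$. It therefore remains only to prove \eqref{eq:main2} at $t=0$.

\section{Initial condition}\label{sec:init}

We move the difference operators in \eqref{eq:main2} from $H_{\check g}$ onto $H_h$ by an integration by parts. We then commute each one to its own position along $h$, where its effect can be read off.

\subsection{Integration by parts}

For $G\in\cA$ and $y\in\zz$ define
\begin{equation}\label{eq:Y}
Y_yG(\delta)=\oint\frac{\dd z}{2\pi\I z}\,\rho_\delta(z)\,\xi(z)^{-y}\,G(\delta+\sigma_z),\qquad\rho_\delta(z)=\prod_{j=1}^m\frac{qz-u_j}{qz-v_j}.
\end{equation}
The contour is a large circle minus a small circle around $-1/q$. It encloses the poles $0$, $-1$ and $v_i/q$. As in Lemma \ref{lem:class}, $Y_yG\in\cA$. The residues at the points $v_i/q$ add up to
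\begin{equation}\label{eq:Yres}
Y^{\rm res}_yG(\delta)=\sum_{i=1}^m\frac{\prod_j(1-u_j/v_i)}{\prod_{j\ne i}(1-v_j/v_i)}\,\xi(v_i/q)^{-y}\,G(U;v_1,\dots,v_i/q,\dots,v_m).
\end{equation}

\begin{lem}\label{lem:adjoint}
If $G\in\cA$ and $G'\in\cA_{-y}$, then $\cI[G\cdot X_{-y}G']=\cI[Y_yG\cdot G']$.
\end{lem}

\begin{proof}
Write $\cI_m$ for the $m$-th term of \eqref{eq:I}, and let $m\ge1$. By symmetry, in $\cI_m[G\cdot X_{-y}G']$ we may replace the sum \eqref{eq:X} by $m$ times its last term. Put $v=v_m$. The factors of $\Pi\gamma_m$ which involve $v$ are
\begin{equation}\label{eq:vfactors}
\frac{\prod_{j<m}(qv/v_j)_\infty(v_j/v)_\infty}{\prod_{j\le m}(u_j/v)_\infty(qv/u_j)_\infty}.
\end{equation}
Move the $v$ contour from radius $1/r$ to radius $1/(qr)$. In this annulus $G$ is holomorphic, and so is $\xi(v)^{-y}G'(U;\dots,qv)$ because $G'\in\cA_{-y}$. Since $q<r^2<1$, the only poles crossed are $v=u_j/q$. They are simple for almost every $U$.

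On the new contour substitute $v\mapsto v/q$. Then \eqref{eq:vfactors} becomes the corresponding part of $\Pi$ times $\prod_j(1-u_j/v)\big/\prod_{j<m}(1-v_j/v)$. By symmetry again, this contour contributes $\cI_m[Y_y^{\rm res}G\cdot G']$.

The $m$ poles contribute equally, which turns $m/m!^2$ into $1/(m-1)!^2$. Consider $v=u_m/q=:z$, and let $\delta'=U'-V'$ be the divisor of the first $m-1$ pairs. The factors $G$ and $G'$ become $G(\delta'+\sigma_z)$ and $G'(\delta')$. Minus the residue of $(q)_\infty^2\big/\big(v\,(u_m/v)_\infty(qv/u_m)_\infty\big)$ at this pole is $1$. The other factors of $\Pi\gamma_m$ become
\[\Pi(U';V')\prod_{j<m}\frac{(u_j/u_m)_\infty(qv_j/u_m)_\infty}{(qu_j/u_m)_\infty(v_j/u_m)_\infty}=\Pi(U';V')\,\rho_{\delta'}(z).\]
So the poles contribute $\cI_{m-1}[Y^\circ_yG\cdot G']$, where $Y_y^\circ$ is defined by \eqref{eq:Y} with the contour $|z|=r/q$.

This last circle encloses $0$ and $-1$, but neither $-1/q$ nor any $v_i/q$. Hence $Y_y=Y_y^\circ+Y_y^{\rm res}$ on the contours of \eqref{eq:I}. Both $Y_yG$ and $Y^\circ_yG$ are bounded there by $C^{m+1}$, so \eqref{eq:Pibound} allows us to sum over $m$. This proves the lemma, since $X_{-y}$ and $Y^{\rm res}_y$ vanish for $m=0$.
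\end{proof}

Let $J=F_{0,-1}$, that is, $J(\delta)=\prod_iu_i/v_i$. Let $\cP$ be the set of $G\in\cA$ whose only poles are at $u_i=-1$. For such $G$, \eqref{eq:stable} also holds at $w=0$, by continuity.

\begin{lem}\label{lem:onepoint}
For $G\in\cP$ and $d\in\zz$ we have $\cI[J^dG]=(q^{d+1})_\infty\,G(0)$.
\end{lem}

\begin{proof}
Both $\Pi$ and $J$ are invariant under $(U,V)\mapsto(\lambda U,\lambda V)$, and $G_m(\lambda U;\lambda V)$ is holomorphic in $|\lambda|\le1$. Averaging over $|\lambda|=1$ replaces $G_m$ by its value at the origin, which is $G(0)$. So we may assume $G=1$.

By \eqref{eq:three} and \eqref{eq:conj}, $q^dX_0J^d=J^d-J^{d-1}$. By \eqref{eq:Y}, $Y_01=1$. Lemma \ref{lem:adjoint} then gives $\cI[J^{d-1}]=(1-q^d)\,\cI[J^d]$. Finally $\cI[J^d]\to1$ as $d\to\infty$, because $|J|=r^{2m}$ on the contours.
\end{proof}

\subsection{Reading off the heights}

\begin{lem}\label{lem:commute}
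If $x\ge y$ and $G\in\cA_x$, then $Y_yA_xG=A_xY_yG$.
\end{lem}

\begin{proof}
Put $e(z)=\xi(z)^x/(1+z)$ and take $\delta$ generic. The divisor $\delta+\sigma_z$ has the additional variables $u=qz$ and $v=z$, so by \eqref{eq:X} and \eqref{eq:stable},
\[A_xG(\delta+\sigma_z)=\sum_i\gamma_i\,\frac{qz-v_i}{qz-qv_i}\,e(v_i)\,G(\delta-\sigma_{v_i}+\sigma_z)+(1-q^{-1})\,\kappa_\delta(z)\,e(z)\,G(\delta).\]
Insert this into \eqref{eq:Y}. Since $\rho_\delta(z)\frac{qz-v_i}{qz-qv_i}=\rho_{\delta-\sigma_{v_i}}(z)$, the sum over $i$ produces $A_xY_yG(\delta)$. The last term produces a multiple of
\[\oint\frac{\dd z}{z(1+z)}\,\rho_\delta(z)\,\kappa_\delta(z)\,\xi(z)^{x-y}.\]
This integral is zero, because the integrand is regular at $-1/q$ and is $O(z^{-2})$ at infinity.
\end{proof}

Put $\cP_{x,n}=F_{x,n}\cP$. This is a subspace of $\cA_x$.

\begin{lem}\label{lem:sweep}
Let $h\in\cW$, write $n_x=n_x(h)$, and let $G\in\cP_{x,n_x}$. Then
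\begin{enumerate}
\item[(i)] $M_x(h)G\in\cP_{x+1,n_{x+1}}$ and $M_x(h)G(0)=G(0)$;
\item[(ii)] $Y_xG\in\cP_{x,n_x}$ and $Y_xG(0)=q^{-n_x}G(0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $n=n_x$ and $G=F_{x,n}G'$ with $G'\in\cP$. We already know that both new functions lie in $\cA$, so we only need to locate their poles.

(i) The value at $0$ is unchanged because $A_x$ vanishes for $m=0$. If $\eta_x=0$, the claim follows from $F_{x,n}/F_{x+1,n}=\prod_i\frac{1+v_i}{1+u_i}\in\cP$. If $\eta_x=1$, then \eqref{eq:conj} gives
\[M_xG=F_{x+1,n+1}\cdot\prod_i\frac{u_i(1+v_i)}{v_i(1+u_i)}\cdot(1-A_0)G'.\]
By \eqref{eq:X}, the poles of $(1-A_0)G'$ at $u_i=0$ and $v_i=-1$ are at most simple. This function also vanishes at $v_i=0$, where $\gamma_i=1$ and $\gamma_j=0$ for $j\ne i$. Hence $M_xG\in\cP_{x+1,n+1}$.

(ii) We have $Y_xG=q^{-n}F_{x,n}Y_0G'$. Formula \eqref{eq:Y} shows that $Y_0G'$ has no pole at $u_i=0$ or $v_i=0$. Its integrand is regular at $z=-1$ and has a simple pole at $z=0$, so $Y_0G'=JG'+Y_0^{\rm res}G'$. By \eqref{eq:Yres} there is no pole at $v_i=-1$ either, and $Y_0G'(0)=G'(0)$.
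\end{proof}

\begin{prop}\label{prop:static}
Let $h\in\cW$ have all its local extrema in $(-L,L)$, let $-L\le z_1\le\dots\le z_l\le L$ be integers, and let $n\in\zz$. Then
\[\cI\big[H_h\cdot X_{-z_1}\cdots X_{-z_l}F_{-L,-n}\big]=\big(q^{n-n_L(h)+1}\big)_\infty\prod_{i=1}^lq^{-n_{z_i}(h)}.\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:class} each $X_{-z_i}$ acts on an element of $\cA_{-z_i}$. By Lemma \ref{lem:adjoint} the left hand side therefore equals $\cI[F_{-L,-n}G]$, where $G=Y_{z_l}\cdots Y_{z_1}H_h$.

Use Lemma \ref{lem:commute} to move $Y_{z_1},\dots,Y_{z_l}$ in turn into the product \eqref{eq:H}, until $Y_{z_i}$ acts after the $M_x$ with $x<z_i$ and before those with $x\ge z_i$. The product starts from $F_{-L,n_{-L}}\in\cP_{-L,n_{-L}}$, and Lemma \ref{lem:sweep} applies to every factor. We get $G\in\cP_{L,n_L(h)}$ and $G(0)=\prod_iq^{-n_{z_i}(h)}$. Thus $F_{-L,-n}G\in J^{n-n_L(h)}\cP$, and Lemma \ref{lem:onepoint} finishes the proof.
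\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section \ref{sec:kolm} we may take $t=0$. Choose $L$ so that $(-L,L)$ contains the $y_i$ and the local extrema of $h$ and $g$. The product \eqref{eq:H} for $\check g$ starts from $F_{-L,-n_L(g)}$, and its factors are
\[M_{-y-1}(\check g)=1-\eta_y(g)\,q^{n_{y+1}(g)}\,\frac{X_{-y}-qX_{-y-1}}{1-q},\qquad-L\le y<L.\]
These equal $1$ when $y$ is to the left of all local minima of $g$. Hence $X_{-y_1}\cdots X_{-y_k}H_{\check g}$ expands into monomials ordered as in Proposition \ref{prop:static}. By that proposition, multiplying by $H_h$ and applying $\cI$ replaces each $X_{-z}$ by $q^{-n_z(h)}$, and $F_{-L,-n_L(g)}$ by $(q^{d_L+1})_\infty$. Under this substitution $M_{-y-1}(\check g)$ becomes
\[1-\eta_y(g)\big(1-\eta_y(h)\big)q^{d_{y+1}}=1-\uno{d_{y+1}>d_y}\,q^{d_{y+1}}.\]
These are the factors of \eqref{eq:D} with $-L<x\le L$. There are none with $x\le-L$, and those with $x>L$ multiply to $(q^{d_L+1})_\infty$.
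\end{proof}

\section{Comparison with TASEP}\label{sec:comp}

\subsection{An integral over the corners}

Formula \eqref{eq:H} has one factor for each particle. We now rewrite it with one factor for each corner of $h$. Let $x_1<\dots<x_s$ be the local extrema of $h$, so that $s$ is odd and the minima are the $x_a$ with $a$ even. Write $F_a=F_{x_a,n_{x_a}(h)}$. The minima will be weighted by the entire function
\[\varphi(z)=\sum_{j\ge0}\varphi_jz^j=\frac1{(q)_\infty}\sum_{l\ge0}\frac{q^l}{(q)_l}\prod_{k\ge0,\,k\ne l}(1-zq^k).\]
It satisfies $\varphi(1)=1$ and $|\varphi(z)|\le(-|z|)_\infty/(q)_\infty^2$. For $|z|<1$, Euler's series for $1/(z)_\infty$ gives $\sum_{d\ge0}z^d(q^{d+1})_\infty=(q)_\infty/(z)_\infty$ and $\sum_{d\ge0}z^d/(q^{d+1})_\infty=\varphi(z)(q)_\infty/(z)_\infty$. Comparing coefficients,
\begin{equation}\label{eq:phi}
\sum_{j\ge0}\varphi_j\,(q^{d-j+1})_\infty=\frac1{(q^{d+1})_\infty},\qquad d\ge0.
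\end{equation}

Fix radii $q/r<r_2<\dots<r_s<r$. Given subsets $S_2,\dots,S_s$ of $\{1,\dots,m\}$, define $m$-tuples $V^s,\dots,V^0$ as follows. Start with $V^s=V$. For $a\ge2$ obtain $V^{a-1}$ from $V^a$ by replacing the entries indexed by $S_a$ with new variables $w$ on the circle $|w|=r_a$. Finally let $V^0=U$ and $S_1=\{1,\dots,m\}$. Put
\[\beta_a=V^{a-1}-V^a,\qquad\sC_a=\det\Big[\frac1{V^{a-1}_i-V^a_j}\Big]_{i,j\in S_a},\qquad\text{so that}\quad\beta_1+\dots+\beta_s=\delta.\]

\begin{prop}\label{prop:corners}
For $|u_i|=r$ and $|v_i|=1/r$,
\begin{multline}\label{eq:corners}
\sC(U;V)\,H_h(U;V)=\sum_{S_2,\dots,S_s}\ \prod_{a=2}^s\frac1{|S_a|!}\oint\prod_w\frac{\dd w}{2\pi\I}\ \prod_{a=1}^s\sC_a\,F_a(\beta_a)\\
\times\prod_{a\ \mathrm{even}}\varphi\big(J(\beta_a)^{-1}\big)\,\exp\Big(\sum_{a>a'}B(\beta_a,\beta_{a'})\Big).
\end{multline}
\end{prop}

\begin{proof}
Fix $m\ge1$ and $U$. We use the $q$-Whittaker polynomials $P_\lambda(V)$, which are the Macdonald polynomials with parameters $(q,0)$. They are extended to all integer sequences $\lambda_1\ge\dots\ge\lambda_m$ by $P_{\lambda+(1,\dots,1)}=v_1\cdots v_mP_\lambda$. We need three standard facts; see \cite[Ch.~VI]{Mac95} and \cite[Sec.~3.1]{BC14}.
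\begin{enumerate}
\item[(a)] $\sD P_\lambda=q^{\lambda_m}P_\lambda$, where $\sD=\sum_i\prod_{j\ne i}\frac{v_j}{v_j-v_i}T_i$ and $T_i$ replaces $v_i$ by $qv_i$.
\item[(b)] The $P_\lambda$ are orthogonal on the unit torus for $\frac1{m!}\prod_{i\ne j}(w_i/w_j)_\infty\prod_i\frac{\dd w_i}{2\pi\I w_i}$, with squared norms $\prod_{i<m}(q^{\lambda_i-\lambda_{i+1}+1})_\infty^{-1}$.
\item[(c)] $\prod_{i,j}(v_i/w_j)_\infty^{-1}=\sum_{\lambda_m\ge0}P_\lambda(V)P_\lambda(W^{-1})\prod_{i\le m}(q)^{-1}_{\lambda_i-\lambda_{i+1}}$ when all $|v_i|<|w_j|$, with $\lambda_{m+1}=0$.
\end{enumerate}
By (b) and (c), for every $\lambda$ and for a common circle around the origin enclosing the $v_i$,
\begin{equation}\label{eq:kernel}
\frac{(q)_\infty^m}{m!}\oint\prod_i\frac{\dd w_i}{2\pi\I w_i}\ \frac{\prod_{i\ne j}(w_i/w_j)_\infty}{\prod_{i,j}(v_i/w_j)_\infty}\,P_\lambda(W)=(q^{\lambda_m+1})_\infty\,P_\lambda(V).
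\end{equation}

\emph{Step 1: telescoping.} We let operators act on symmetric formal power series in $V$ multiplied by a power of $v_1\cdots v_m$. Put $\Gamma=\prod_{i,j}(v_i/u_j)_\infty^{-1}$. By \eqref{eq:X} and \eqref{eq:conj},
\[q^{-n}X_x=(F_{x,n}/\Gamma)\ \sD\ (\Gamma/F_{x,n}).\]
By (a), the series
\[N_{x,n}:=(q^{1-n}X_x)_\infty=\sum_{k\ge0}\frac{(-1)^kq^{k(k+1)/2}}{(q)_k}\,(q^{-n}X_x)^k\]
therefore converges coefficientwise. Let $\mathsf a=q^{-n}X_x$ and $\mathsf b=q^{-n-1}X_{x+1}$. Lemma \ref{lem:quad} says that $(\mathsf b-\mathsf a)\mathsf a=q\mathsf b(\mathsf b-\mathsf a)$. Hence
\[\mathsf b^k-\mathsf a^k=\sum_{j=0}^{k-1}\mathsf b^j(\mathsf b-\mathsf a)\mathsf a^{k-1-j}=q^{1-k}\,\frac{1-q^k}{1-q}\,(\mathsf b-\mathsf a)\,\mathsf a^{k-1}.\]
Summing over $k$ and using $q^{-n}A_x=\frac q{1-q}(\mathsf b-\mathsf a)$ gives
\begin{equation}\label{eq:telescope}
(1-q^{-n}A_x)\,N_{x,n}=N_{x+1,n+1}.
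\end{equation}
Let $\widetilde N_{x,n}=\sum_j\varphi_jN_{x,n+j}$. If $G\in\cP_{x,n}$, then $\Gamma G/F_{x,n}$ is a power series, so its expansion involves only $P_\lambda$ with $\lambda_m\ge0$. By \eqref{eq:phi}, $G=N_{x,n}\widetilde N_{x,n}G$.

By Lemma \ref{lem:sweep}(i) we may insert this identity into \eqref{eq:H} at each local minimum. We then apply \eqref{eq:telescope} along the block of particles which follows it. Writing $N_a$ and $\widetilde N_a$ for the operators at $(x_a,n_{x_a}(h))$, we obtain
\[H_h=N_s\widetilde N_{s-1}\cdots N_3\widetilde N_2\,F_1.\]

\emph{Step 2: integral kernels.} Let $G^1=F_1$, $G^2=\widetilde N_2G^1,\dots,G^s=H_h$ be the successive partial products. Integrating \eqref{eq:kernel} term by term shows inductively that $G^a$ is holomorphic for $0<|v_i|<r$, and that for odd $a\ge3$
\begin{multline}\label{eq:step}
\sC(U;V)\,G^a(V)=\frac1{m!}\oint\prod_i\frac{\dd w_i}{2\pi\I}\ \sC(W;V)\,F_a(W-V)\\
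\times e^{B(W-V,\,U-W)}\ \sC(U;W)\,G^{a-1}(W).
\end{multline}
Here the $w_j$ lie on a circle with $\max_i|v_i|<|w_j|<r$, and we take $|v_i|>qr$ so that $B$ converges. To obtain this form we have rewritten the kernel in \eqref{eq:kernel}, multiplied by $\Gamma(W)/\Gamma(V)$, in the same way as in \eqref{eq:Pi}. For even $a$ the integrand has the additional factor $\varphi\big(J(W-V)^{-1}\big)$, because $F_{x,n+j}=F_{x,n}J^{-j}$.

Suppose that the $v_i$ are distinct and that $r_a<|v_i|<r$, and shrink the $w$ contours to radius $r_a$. Only the poles of $\sC(W;V)$ are crossed. Each $v_i$ can be taken by at most one $w_j$, and the residue of $\sC(W;V)$ at $w_i=v_i$, $i\notin S$, is its principal minor indexed by $S$. The integrand is symmetric in $W$, so each $S$ arises in $m!/|S|!$ equivalent ways. The resulting identity extends to coinciding $v_i$ by continuity. Applying it for $a=s,s-1,\dots,2$, and noting that $U-V^{a-1}=\sum_{a'<a}\beta_{a'}$, proves \eqref{eq:corners} for $r_s<|v_i|<r$.

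Both sides of \eqref{eq:corners} are meromorphic in the region $r_s<|v_i|<r_2/q$, so the identity holds for $|v_i|=1/r$ as well.
\end{proof}

Apply the proposition to $h$ and to $\check g$, and mark the objects belonging to $\check g$ with primes. By \eqref{eq:main} and \eqref{eq:Pi},
\begin{equation}\label{eq:full}
\ee_h\big[D(h_t,g)\big]=\sum_{m\ge0}\frac{(-1)^m}{m!^2}\sum_{(S_a),(S'_b)}\ \oint\ T\,\Lambda\,e^{Q}.
\end{equation}
Each variable is integrated over its circle against $\dd w/2\pi\I$. The factor $\Lambda$ is the product of all the factors $\varphi$, and
\begin{gather*}
T=e^{t\cE(\delta)}\,\frac{\prod_a\sC_aF_a(\beta_a)\,\prod_b\sC'_bF'_b(\beta'_b)}{\prod_{a\ge2}|S_a|!\,\prod_{b\ge2}|S'_b|!},\\
Q=\sum_{a>a'}B(\beta_a,\beta_{a'})+\sum_{b>b'}B(\beta'_b,\beta'_{b'})-B(\delta,\delta).
\end{gather*}
When $t=\tau/(1-q)$, the factor $T$ does not depend on $q$.

\subsection{Proof of Theorem \ref{thm:comp}}

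Put $\ep=\tau^{-1/3}$, which we may assume to be small. Fix $q_0<1$. Below, $C$ and $c$ are positive constants which depend only on $K$ and $q_0$, and all bounds hold for every $q\in(0,q_0]$.

After rounding and enlarging $K$ we may assume that $a_j+y_j\in2\zz$. Let $g(x)=\min_j(a_j+|x-y_j|)$, whose local minima are the $y_j$. By regularity, the two functions $h$ and $\check g-\tau/2$ have the following properties. They have at most $2K$ corners, which lie in $[-K\ep^{-2},K\ep^{-2}]$ and are at least $c\ep^{-2}$ apart. Their values are $O(\ep^{-1})$ at local maxima and at most $-c\ep^{-2}$ at local minima.

Let $R=4K+4$. Choose $r=e^{-R\ep}$ and $r_a=e^{-(R+s+1-a)\ep}$, and similarly for $\check g$. Write the argument of each integration variable as $\ep\zeta$ with $|\zeta|\le\pi/\ep$. Let $Z$ be the sum of $\zeta^2$ over all variables, and let $\nu\le Cm$ be their number. We consider terms with $m\ge1$.

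\smallskip
\emph{The factor $T$.} We claim that
\begin{equation}\label{eq:T}
|T|\le C^m\ep^{-\nu}e^{-\ep m^2/4}e^{-cZ},
\end{equation}
with a further factor $e^{-c/\ep}$ if $S_a$ or $S'_b$ is nonempty at some local minimum.

Lemma \ref{lem:cauchy} applies to every $\sC_a$ and $\sC'_b$. Their sizes add up to $\nu$, and two of them have size $m$. So their product is at most $C^m\ep^{-\nu}e^{-\ep m^2/4}$.

Next let $\omega(w)=4|w|/|1+w|^2$. For $w=e^{\alpha+\I\ep\zeta}$ we have $1/\omega=1-\sin^2(\ep\zeta/2)+\sinh^2(\alpha/2)$. On our circles this gives
\begin{equation}\label{eq:omega}
\omega-1\ge\log\omega\ge\ep^2(\zeta^2/\pi^2-C).
\end{equation}
Extending $\omega$ multiplicatively to divisors, we have
\[|F_a(\beta_a)|=\omega(\beta_a)^{-x_a/2}\,|J(\beta_a)|^{-h(x_a)/2}.\]
At a local maximum the second factor is at most $C^m$. At a local minimum $|J(\beta_a)|\le e^{-\ep|S_a|}$, so it is at most $e^{-c|S_a|/\ep}$. The same holds for $\check g$, once we have taken out the overall factor $|J(\delta)|^{-\tau/4}$.

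Each variable $w$ appears with a plus sign in one $\beta_a$ and with a minus sign in one $\beta_{a'}$ with $a'<a$, or likewise for $\check g$. It therefore carries the weight $\omega(w)^{-(x_a-x_{a'})/2}$, which is at most $Ce^{-c\zeta^2}$ by \eqref{eq:omega}.

Each $u_i$ and $v_i$ carries a power of $\omega$ with exponent at most $K\ep^{-2}$ in absolute value, together with its share of $|e^{t\cE}|\,|J|^{-\tau/4}$. Since $\Re\frac1{1+w}=\frac12-\frac14\omega\sinh\alpha$, the logarithm of its weight is at most
\[K\ep^{-2}|\log\omega|-\tfrac\tau4\big(\omega\sinh(R\ep)-R\ep\big)\le C-\big(\tfrac R4-K\big)\ep^{-2}(\omega-1)\le C-c\zeta^2.\]
Here we used \eqref{eq:omega} in both steps. This proves the claim.

\smallskip
\emph{The factors $e^Q$ and $\Lambda$.} The modulus of $Q$ can be of order $m^2$, which \eqref{eq:T} could not absorb. However, its real part is almost negative. Let $\tilde\beta$ denote the radial projection of a divisor $\beta$ to the unit circle, so that $p_{-k}(\tilde\beta)=\overline{p_k(\tilde\beta)}$. Since $\sum_a\beta_a=\sum_b\beta'_b=\delta$, the real part of the coefficient of $\frac{q^k}{k(1-q^k)}$ in $Q$, evaluated at the projected divisors, is
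\[-\tfrac12E_k^2,\qquad\text{where}\quad E_k^2=\sum_a|p_k(\tilde\beta_a)|^2+\sum_b|p_k(\tilde\beta'_b)|^2.\]
The projection changes each $p_{\pm k}$ by at most $\theta_k=Cm\ep ke^{C\ep k}$. The real part of the actual coefficient is thus at most $-\frac12E_k^2+C\theta_kE_k+C\theta_k^2\le C\theta_k^2$. Summing over $k$,
\begin{equation}\label{eq:ReQ}
\Re Q\le C\ep^2m^2.
\end{equation}
Our divisors have degree zero, so $p_{\pm k}(\beta)$ is a signed sum of terms $w^{\pm k}-1$. Each of these is at most $\ep ke^{C\ep k}(C+|\zeta|)$ in modulus. By Cauchy--Schwarz, $|Q|\le C\ep^2m(m+Z)$. Together with \eqref{eq:ReQ} this gives
\begin{equation}\label{eq:eQ}
|e^Q-1|\le C\ep^2m(m+Z)\,e^{C\ep^2m^2}.
\end{equation}
The arguments of $\varphi$ have modulus at most $e^{C\ep m}$, so $|\Lambda|\le Ce^{C\ep^2m^2}$. Moreover $\Lambda=1$ when $S_a$ and $S'_b$ are empty at all local minima.

\smallskip
\emph{Summation.} Let $\Sigma$ be the series obtained from \eqref{eq:full} by keeping only the terms in which $S_a$ and $S'_b$ are empty at all local minima, and replacing $e^Q$ by $1$. It does not depend on $q$. Each variable contributes a length element of at most $C\ep\,\dd\zeta$, which cancels $\ep^{-\nu}$ in \eqref{eq:T}. For small $\ep$ the factor $e^{-\ep m^2/4}$ absorbs $e^{C\ep^2m^2}$. There are at most $C^m$ choices of the subsets. Hence \eqref{eq:T}, \eqref{eq:ReQ} and \eqref{eq:eQ} give
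\[\big|\ee_hD(h_{\tau/(1-q)},g)-\Sigma\big|\le\big(\ep^2+e^{-c/\ep}\big)\sum_{m\ge1}\frac{C^m}{m!^2}\le C\ep^2\]
for all $q\in(0,q_0]$. As $q\to0$ the expectation converges to $\pp^{\rm TASEP}_h(h_\tau\le g)$, by dominated convergence in \eqref{eq:taylor}. So this probability is also within $C\ep^2$ of $\Sigma$, and
\begin{equation}\label{eq:almost}
\big|\ee_hD(h_{\tau/(1-q)},g)-\pp_h^{\rm TASEP}(h_\tau\le g)\big|\le C\tau^{-2/3}.
\end{equation}
The event $h_\tau\le g$ is the same as $h_\tau(y_j)\le a_j$ for all $j$.

It remains to replace $D$ by the variables $\chi_j$. Let $t=\tau/(1-q)$ and $d_x=\frac12(g(x)-h_t(x))$, and let $y'_j$ be the local maxima of $g$. The ASEP probability in Theorem \ref{thm:comp} is the expectation of $\prod_j(q^{d_{y_j}+1})_\infty$. The function $d$ is nondecreasing where $g$ increases and nonincreasing elsewhere, so \eqref{eq:D} gives
\[\prod_j(q^{d_{y_j}+1})_\infty=D(h_t,g)\prod_j(q^{d_{y'_j}+1})_\infty.\]
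This differs from $D(h_t,g)$ by at most $\sum_j\big(1-D(h_t,g'_j)\big)$, where $g'_j(x)=g(y'_j)+|x-y'_j|$. Apply \eqref{eq:full} and the bounds above with $g'_j$ in place of $g$. The term $m=0$ equals $1$. Since $g(y'_j)\ge-\tau/2+c\ep^{-2}$, every other term has an extra factor $|J(\delta)|^{c\ep^{-2}}\le e^{-c/\ep}$. Thus $\ee_h\big[1-D(h_t,g'_j)\big]\le Ce^{-c/\ep}$, and the theorem follows from \eqref{eq:almost}.\qed

\end{document}
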